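\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Der}{Der}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[K-stability of smooth complete intersections]{K-stability of smooth complete intersections in a linear range of codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

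\begin{document}

\begin{abstract}
We prove that every smooth complete intersection of $c$ hypersurfaces of degree $d\geq 3$ is K-stable, and hence K\"ahler--Einstein, once its dimension is at least $40\,c\,d^2\log d$. For fixed $d$, this range agrees with the Fano range up to a constant factor. We obtain an explicit lower bound for the stability threshold, which is optimal for hypersurfaces. The main new tools are a remainder term for the K-semistability of projective space and a structure theorem for varieties whose second fundamental form has a large base locus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the first theorems of Geometric Invariant Theory says that a smooth hypersurface of degree at least three is stable. K-stability of Fano varieties now has a general theory parallel to GIT. In particular, by \cite{BLZ22,LXZ22}, a Fano variety that is not K-stable has an optimal destabilization, induced by a divisor computing its stability threshold. The analogue of that first theorem, however, is open.

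\begin{conj}[see {\cite[Conjectures 1.1 and 1.2]{CDD26}}, {\cite[Problem 6]{XZ26}}]\label{conj}
Every smooth Fano complete intersection in projective space, other than a linear space or a quadric, is K-stable.
\end{conj}

The difficulty is that an optimal degeneration of a complete intersection need not be a complete intersection. In this paper we bound the invariants of an arbitrary divisor over $X$ without describing the degeneration that it induces.

\begin{thm}\label{thm:main}
Let $X\subset\bP^{n+c}$ be a smooth complete intersection of $c\geq1$ hypersurfaces of degree $d\geq 3$. If
\begin{equation}\label{eq:range}
n\geq 40\,c\,d^2\log d,
\end{equation}
then $X$ is K-stable. In particular, $X$ admits a K\"ahler--Einstein metric.
\end{thm}

Such an $X$ is Fano exactly when $n\geq c(d-1)$, so the order of growth in $c$ of \eqref{eq:range} is optimal. For each $d$ and large $n$, the theorem settles Conjecture \ref{conj} for a fixed positive proportion of the possible codimensions.

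Let us compare this with earlier work. Write $r=n+1-c(d-1)$ for the Fano index. A \emph{general} member of each family in Conjecture \ref{conj} is K-stable by \cite{CDD26}. \emph{Every} smooth hypersurface of degree $d\geq3$ is known to be K-stable when $r\leq 2$ or $n\geq r^3$ \cite{Fuj19b,AZ22,AZ23}, and when $d\leq4$ or $n\leq 2d$ (see \cite{LX26} and the work on cubics cited there). For a fixed $d\geq5$, these results cover finitely many dimensions. In higher codimension, the cases known to us are intersections of two quadrics \cite{AGP06} and certain families of index one \cite{Zhu20,AZ23,Hu26}.

Theorem \ref{thm:main} follows from a quantitative statement. Here $S(E)$ is the expected vanishing order of the hyperplane class along $E$.

\begin{thm}\label{thm:delta}
Let $X$ be as in Theorem \ref{thm:main}, and set $e=c(d-1)$ and $\rho=n+2-2c$. Every prime divisor $E$ over $X$ satisfies
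\begin{equation}\label{eq:main}
(n+1)\,S(E)\leq\Big(1+\frac{e}{\rho}\Big)A_X(E).
\end{equation}
Consequently $\delta(X)\geq \frac{(n+1)\rho}{r(\rho+e)}>1$.
\end{thm}

For $c=1$ the bound is attained. The blow-up of a generalized Eckardt point, for instance on the Fermat hypersurface, has $A_X(E)=n$ and $(n+1)S(E)=n+d-1$ (cf.\ \cite{AZ22}).

To prove \eqref{eq:main}, we extend $\ord_E$ to the ambient space. The K-semistability of projective space gives an inequality there, but it is too weak. Theorem \ref{thm:remainder} improves it by a remainder term. The remainder measures how many conditions a line must satisfy in order to have contact of a given order with the space of arcs of the valuation. The equations of $X$ provide many such conditions, and we must show that they are independent. It is easy to show this up to an error proportional to $c$, but that error is too large when $c$ grows with $n$. We remove it by means of the following result in projective differential geometry.

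\begin{thm}\label{thm:II}
Let $W$ be an irreducible affine cone in a complex vector space. Let $\gamma$ be the codimension in $T_xW$ of the base locus of the second fundamental form at a general point $x$. There are integers $q,k\geq 0$ with $q+k/2\leq\gamma$ such that every dense open subset of $W$ meets an irreducible cone $W'\subset W$ that has codimension at most $5k$ in $W$ and codimension at most $q$ in its linear span.
\end{thm}

\begin{remark}
We do not prove Conjecture \ref{conj} in full. Our argument needs the degrees to be equal (in Lemma \ref{lem:katz}) and at least three (to have $\rho>r$). It does not reach the range of small index.
\end{remark}

\begin{remark}
We borrow several ideas. The description of log discrepancies by arcs is from \cite{ELM04}, and the concave transform in Section \ref{sec:remainder} is that of \cite{BC11,WN14}. The use of singular loci and exponential sums to show that forms are independent goes back to Birch \cite{Bir62}. It was applied to jets in \cite{GHL24}, and a linear dependence on the number of forms in Birch's problem was obtained in \cite{Mye18}. Lemma \ref{lem:quadrics} is in the spirit of geometric rank \cite{KMZ20}. The proof of Theorem \ref{thm:II} extends the classical argument that a general contact locus is linear; see \cite{GH79}.
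\end{remark}

Section \ref{sec:prelim} fixes notation and recalls an estimate of Katz. The remainder term is established in Section \ref{sec:remainder}. In Section \ref{sec:polars} we prove Theorem \ref{thm:II} and deduce the independence of polars. Section \ref{sec:proof} contains the proofs of Theorems \ref{thm:main} and \ref{thm:delta}.

\section{Notation and preliminaries}\label{sec:prelim}

We work over $\C$, and $\log$ is the natural logarithm.

\subsection{Stability thresholds}
Let $X\subset\bP^{n+c}$ be a smooth Fano complete intersection with hyperplane class $H$, so that $-K_X=rH$. For a prime divisor $E$ over $X$, let $A_X(E)$ be its log discrepancy, and set
\[
S(E)=\frac1{H^n}\int_0^\infty\vol(H-tE)\,dt,\qquad \delta(X)=\inf_E\frac{A_X(E)}{r\,S(E)}.
\]
If $\delta(X)>1$, then $X$ is K-stable \cite{Fuj19a,FO18,BJ20}, and so K\"ahler--Einstein \cite{CDS15,Tia15}.

The valuation $\ord_E$ filters $R=\bigoplus_kH^0(X,kH)$, and the average weight on $R_k$ is $S(E)k+o(k)$. The subfiltration generated in degrees at most $k_0$ has average weight $S_{k_0}k+o(k)$ for some $S_{k_0}$, and
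\begin{equation}\label{eq:fujita}
\lim_{k_0\to\infty}S_{k_0}=S(E)
\end{equation}
by Fujita approximation for filtrations (\cite{BC11}, see also \cite[Section 5]{BJ20}). When $E$ is dreamy, as is the case for an optimal destabilization \cite[Theorem 1.1]{BLZ22}, the sequence is eventually constant.

\subsection{Norms and determinants}
Let $\fo$ be a discrete valuation ring, essentially of finite type over $\C$, with uniformizer $\pi$ and fraction field $F$. A lattice $\Lambda$ in a finite dimensional $F$-vector space defines a \emph{norm} $w(g)=\max\{i\mid g\in\pi^i\Lambda\}$. For a basis $b=(b_1,b_2,\dots)$, let $w(\det b)$ be the valuation of its determinant with respect to a basis of $\Lambda$. Then
\begin{equation}\label{eq:det}
w(\det b)=\sum_i\max\{w(g)\mid g\in b_i+\langle b_{i+1},b_{i+2},\dots\rangle\}\ \geq\ \sum_iw(b_i).
\end{equation}
Given normed spaces $P_k$ with bases $b^{(k)}$, for $k\geq0$, we put
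\[
\Theta=\liminf_{\epsilon\to0^+}\ \epsilon\cdot\frac{\sum_k \exp(-\epsilon k)\,w(\det b^{(k)})}{\sum_k\exp(-\epsilon k)\dim P_k}.
\]
The \emph{Gauss norm} $w_0$ of a polynomial, or of a power series with bounded denominators, is the least valuation of its coefficients.

\subsection{Ranks and polars}
Let $g$ be a form of degree $d\geq2$ on a vector space $U$. Its \emph{polars} are defined by $g(x+sh)=\sum_js^jg^{(j)}(x;h)$. Its (Birch) \emph{rank} $\rk g$ is the codimension of the cone $\{dg=0\}$. If $U'\subset U$ is a linear subspace, then the dimension theorem for cones gives
\begin{equation}\label{eq:restrict}
\rk g-2\codim U'\leq\rk(g|_{U'})\leq\rk g.
\end{equation}
The \emph{index} of a linear combination $\sum a_ig_i$ of an ordered list of forms is the largest $i$ with $a_i\neq0$. The zero combination has index $0$.

\begin{lem}\label{lem:katz}
Let $\kappa$ be a real number. Let $\cK\subset U$ be defined by polynomials of degree less than $d$, with $\codim\cK\geq\kappa$. Let $g_1,\dots,g_s$ be forms of degree $d$ such that every combination of index $i\geq1$ has rank at least $2(\kappa+i)$. Then $\cK\cap\{g_1=\dots=g_s=0\}$ has codimension at least $\kappa+s$.
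\end{lem}

\begin{proof}
By the Lefschetz principle we may work over $\overline{\mathbb F}_p$ with $p>d$. Put $u=\dim U$, and let $\chi$ be a non-trivial additive character of $\mathbb F_q$. By \cite[Theorem 4]{Kat99}, if a polynomial $G$ over $\mathbb F_q$ of degree at most $d$ has degree $d$ part $g$, then
\[
\Big|\sum_{x\in U(\mathbb F_q)}\chi(G(x))\Big|\leq C(u,d)\,q^{u-(\rk g)/2}.
\]
We count the $\mathbb F_q$-points of the intersection by averaging these sums over $G=\sum a_ig_i+G'$, where $G'$ runs over the linear combinations of the equations of $\cK$. The terms with $a=0$ contribute $q^{-s}\#\cK(\mathbb F_q)=O(q^{u-\kappa-s})$. Those of index $i$ contribute $O(q^{i-s}q^{u-\kappa-i})$. The claim follows from the Lang--Weil estimate.
\end{proof}

\section{A remainder term for the K-semistability of projective space}\label{sec:remainder}

\subsection{Polydiscs and contact points}

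\begin{defn}
A \emph{polydisc} is a tuple $\varphi\in\fo[[u_1,\dots,u_N]]^N$ with $\det d\varphi(0)\neq0$. Put $x=\varphi(0)$ and $\Lambda=d\varphi(0)\fo^N$, and let $a(\varphi)$ be the colength of $\Lambda$ in $\fo^N$. Let $\psi=\sum_{j\geq1}\psi^{(j)}$ be the inverse series, split into homogeneous parts, so that $\varphi(\psi(h))=x+h$. We write $\Theta(\varphi)$ for the invariant $\Theta$ of the spaces of polynomials of degree at most $k$ on $F^N$, with their monomial bases and the norm $w_\varphi(g)=w_0(g\circ\varphi)$.
\end{defn}

One should think of $a(\varphi)$ as a log discrepancy, and of $\Theta(\varphi)$ as the expected vanishing order of $-K_{\bP^N}$. The K-semistability of $\bP^N$ then corresponds to $\Theta(\varphi)\leq a(\varphi)$.

\begin{defn}
Let $J\geq2$, and let $\fo'$ be the local ring of a smooth $\fo$-scheme at a generic point of its special fiber. Suppose that $h\in\Lambda\otimes\fo'$ and that $\psi^{(j)}(h)$ is integral for all $j\leq J$. For $j\leq J$, set
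\[
\Lambda_j(h)=\{\xi\in\Lambda\otimes\fo'\mid d\psi^{(i)}_h(\xi)\text{ is integral for all }i\leq j\},
\]
and let $\ell_j(h)$ be the colength of $\Lambda_j(h)$ in $\Lambda\otimes\fo'$. Thus $\ell_1(h)=0$. We call $h$ a \emph{$J$-contact point} if moreover $\Lambda_J(h)=\{Dh\mid D\in\Der_{\fo}(\fo')\}$.
\end{defn}

Informally, the line $x+sh$ stays in the polydisc up to order $J$, and $h$ moves in a family of such directions of codimension $\ell_J(h)$.

\begin{thm}\label{thm:remainder}
Let $\varphi$ be a polydisc and let $d\geq2$. Put $\omega_J=\frac1{J(J-1)}$ for $2\leq J<d$, and $\omega_d=\frac1{d-1}$. After adjoining a root of $\pi$ to $\fo$, there exist $J$-contact points $h_J$, for $2\leq J\leq d$, such that
\[
\Theta(\varphi)\leq a(\varphi)-\sum_{J=2}^d\omega_J\Gamma_J,\qquad\text{where}\quad\Gamma_J=\sum_{j=2}^J\frac{\ell_j(h_J)-\ell_{j-1}(h_J)}{j}.
\]
\end{thm}

\subsection{Proof of Theorem \ref{thm:remainder}}
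Choose affine coordinates $h$ on $F^N$ in which $x=0$ and $d\varphi(0)$ is the identity. Computed with the monomials in these coordinates, the invariant $\Theta$ of $w_\varphi$ is $\Theta':=\Theta(\varphi)-a(\varphi)$. We will compare $\Theta'$ and the numbers $\Gamma_J$ with values of a single concave function.

\smallskip
\emph{Step 1. Auxiliary variables.}
For $1\leq i\leq N$ and $2\leq j\leq d$, introduce three variables $z_{ij},z'_{ij},z''_{ij}$. Let $P=F[h,z]$ be the polynomial ring in all the variables, with its Gauss norm, and set
\[
q_{ij}=\psi_i^{(j)}(h)+\zeta_{ij},\qquad\zeta_{ij}=z_{ij}^j-z'_{ij}(z''_{ij})^{j-1}.
\]
Call a monomial $s$ \emph{standard} if it has degree less than $j$ in each $z_{ij}$. The products $q^as$, with $s$ standard, form a basis of $P$. This holds for every choice of the forms $\psi^{(j)}_i$. So in each degree, the determinant of this basis with respect to the monomials is a nowhere vanishing polynomial in the coefficients of these forms. Hence it lies in $\C^*$.

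\smallskip
\emph{Step 2. A concave function.}
Identify the standard monomials with the elements of the monoid of all monomials modulo the relations $z_{ij}^j=z'_{ij}(z''_{ij})^{j-1}$. This monoid embeds in a lattice. List the pairs $(i,j)$ by increasing $j$. Order the exponents $\alpha=(a,s)$ first lexicographically in $a$, then by the degree of $s$ in $h$, and then by any total order compatible with addition. Write $b_\alpha=q^as$. Then $b_\alpha b_{\alpha'}$ equals $b_{\alpha+\alpha'}$ plus later terms. Hence
\[
\sigma(\alpha)=\max\{w_0(g)\mid g=b_\alpha+\text{later terms of the same degree}\}
\]
is superadditive. We have $|\sigma(\alpha)|=O(\deg b_\alpha)$, because the change of basis in Step 1 and its inverse have entries of valuation at least $-O(k)$ in degree $k$.

Let $\hat\sigma\geq\sigma$ be the least upper semicontinuous, concave, positively homogeneous majorant of $\sigma$ on the cone spanned by the exponents. By \cite[Theorem 3.1]{WN14}, $\epsilon\,\sigma(\alpha)\to\hat\sigma(p)$ whenever $\epsilon\to0$ and $\epsilon\alpha$ tends to an interior point $p$ of the cone. For $\beta=(\beta_2,\dots,\beta_d)\in\mathbb R_{\geq0}^{d-1}$, define
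\[
\Psi(\beta)=\mathbb E\,\hat\sigma\big((\beta_j\mathbf a_{ij})_{ij},\mathbf s\big).
\]
Here the $\mathbf a_{ij}$ are exponential random variables of mean one, $\mathbf s$ has density proportional to $\exp(-\deg)$ on the cone of standard monomials, and all of them are independent. The function $\Psi$ is concave.

Suppose that we weight the exponents by $\exp(-\epsilon(\sum a_{ij}/\beta_j+\deg s))$, where $a_{ij}=0$ if $\beta_j=0$. Then the law of $\epsilon\alpha$ converges to the law above. So the upper limit of the mean of $\epsilon\,\sigma(\alpha)$ is at most $\Psi(\beta)$. If all $\beta_j$ are positive, this mean converges to $\Psi(\beta)$. By \eqref{eq:det} and Step 1, $\sigma$ sums to zero in each degree. Therefore
\begin{equation}\label{eq:beta0}
\Psi(\beta^0)=0,\qquad\text{where }\beta^0_j=1/j.
\end{equation}

\smallskip
\emph{Step 3. We show that $\Theta'\leq\Psi(\beta^*)$, where $\beta^*_j=1/(j-1)$.}
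Add further variables $y_1,\dots,y_N$. Extend $w_\varphi$ to $P[y]$ by taking the Gauss norm in the coordinates $(u,y,z)$. This multiplies the numerator and the denominator in the definition of $\Theta'$ by the same factor. The norm is also the Gauss norm in the coordinates $(u,t,z)$, where
\[
t_i=u_i+y_i+\sum_j\zeta_{ij}=(h_i+y_i)+\sum_{j=2}^dq_{ij}+\sum_{j>d}\psi_i^{(j)}(h).
\]
Give $u$ and $z$ order $1$, and give $t$ order $d+\frac12$. Since $h=u+O(u^2)$, we may regard the part of lowest order of $g\in P[y]$ as an element of $P[t]$. Its Gauss norm is at least $w_\varphi(g)$.

For $2\leq j\leq d+1$, put $y_{ij}=h_i+y_i+q_{i2}+\dots+q_{i,j-1}$. This polynomial has degree $j-1$. Its part of lowest order is $-q_{ij}$ if $j\leq d$, and $t_i$ if $j=d+1$. So the products
\begin{equation}\label{eq:basis}
s\prod_{i}y_{i,d+1}^{m_i}\prod_{i}\prod_{j\leq d}y_{ij}^{a_{ij}}\qquad(s\text{ standard})
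\end{equation}
have linearly independent lowest parts $\pm t^mq^as$. Count them by $\deg s+d|m|+\sum(j-1)a_{ij}$. The identity
\[
\frac1{1-T^d}\prod_{j=2}^d\frac{1-T^j}{1-T^{j-1}}=\frac1{1-T}
\]
shows that those of degree at most $k$ form a basis of the polynomials of degree at most $k$. As in Step 1, the determinant of this basis lies in $\C^*$.

Sort the products \eqref{eq:basis} by their order, then by $m$, and then by $(a,s)$. Suppose $g$ is one of them plus later ones. In the lowest part of $g$, the coefficient of $t^m$ is $\pm q^as$ plus later terms. Thus $w_\varphi(g)\leq\sigma(a,s)$, and the claim follows from \eqref{eq:det} and Step 2.

\smallskip
\emph{Step 4. We find a $J$-contact point with $\Gamma_J\leq\Psi(\beta^J)$, where $\beta^J_j=0$ for $j\leq J$ and $\beta^J_j=1/j$ for $j>J$.}
Let $I=(q_{ij}\mid j\leq J)$ and $B=P/I$. This is a complete intersection. It is a domain, since $\operatorname{Spec}B$ is flat over the $h$-space with geometrically integral fibers. Give $B$ the quotient norm, and the basis formed by those $b_\alpha$ with $a_{ij}=0$ for $j\leq J$. These precede all the other $b_\alpha$, so \eqref{eq:det} and Step 2 give
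\begin{equation}\label{eq:face}
\Theta(B)\leq\Psi(\beta^J).
\end{equation}

Let $T=(T_1,\dots,T_{\dim B})$ be general $\C$-linear combinations of the variables. Then the image $B_\fo$ of $\fo[h,z]$ in $B$ is finite over $\fo[T]$, and $B$ is free over $F[T]$, say of rank $D$. Let $\nu$ run over the extensions of the Gauss valuation of $F(T)$ to the fraction field of $B$. Their local degrees $D_\nu$ add up to $D$. By Abhyankar's lemma, after adjoining a root of $\pi$ we may assume that every $\nu$ is unramified. Its valuation ring $\fo_\nu$ is then essentially smooth over $\fo$, with \'etale coordinates $T$.

Let $p_\nu=(h_\nu,z_\nu)$ be the tautological $\fo_\nu$-point of $\operatorname{Spec}B_\fo$. We check that $h_\nu$ is a $J$-contact point. For $j\leq J$, the element $\psi_i^{(j)}(h_\nu)=-\zeta_{ij}(z_\nu)$ is integral. The vectors $D'p_\nu$, for $D'\in\Der_\fo(\fo_\nu)$, are exactly the integral tangent vectors of $\operatorname{Spec}B$ at $p_\nu$. Their $h$-components fill up $\Lambda_J(h_\nu)$, provided that each $d\zeta_{ij}(z_\nu)$ with $j\leq J$ is non-zero modulo $\pi$. If this failed, then $z_{ij}$ and $z''_{ij}$ would reduce to zero. We could then replace them by new units with algebraically independent residues, and solve $q_{ij}=0$ for an integral $z'_{ij}$. The reduction of the new point would have larger transcendence degree than that of $p_\nu$. This is impossible, since the latter is already $\dim B$.

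For $j\leq J$, let $m_{ij}(\nu)$ be the Gauss norm of the covector $dq_{ij}(p_\nu)$ modulo the span of the preceding ones. The sum of the $m_{ij'}(\nu)$ over $j'\leq j$ is the least valuation of a maximal minor of the corresponding Jacobian matrix. Since the $d\zeta_{ij'}$ are primitive and involve disjoint variables, this gives
\begin{equation}\label{eq:minors}
\sum_{i}\sum_{j'\leq j}m_{ij'}(\nu)=-\ell_j(h_\nu).
\end{equation}

From now on $a=(a_{ij})_{j\leq J}$. Filter $P$ by the powers of $I$, with $I^l/I^{l+1}=\bigoplus_{|a|=l}Bq^a$. Suppose that $g\in I^l$ has class $\sum s_aq^a\neq0$. The degree $l$ part of the Taylor expansion of $g$ at $p_\nu$ is $\sum s_a(p_\nu)\,dq(p_\nu)^a$, and it has Gauss norm at least $w_0(g)$. Among the exponents with $s_a\neq0$, let $a$ be the lexicographically largest, read from the last pair $(i,j)$. A triangular change of covectors shows that
\[
w_0(g)\leq w_a(s_a):=\min_\nu\big(\nu(s_a)+m(\nu)\cdot a\big).
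\]
Thus $P$ has a filtration with pieces $Bq^a$ on which the induced norm is at most $w_a$.

We estimate $w_a(\det B_k)$ for the degree $k$ part $B_k$ of $B$, with its given basis. Fix a homogeneous basis $v_1,\dots,v_D$ of $B$ over $F[T]$. Regard $w_a$ as a norm on the $F(T)$-vector space $B\otimes F(T)$, and let $n_1,\dots,n_D$ be the terms of the sum \eqref{eq:det} for this basis. Then $n_i=O(1+|a|)$ and $\sum n_i=\sum_\nu D_\nu\,m(\nu)\cdot a+O(1)$. An element $g_iv_i+g_{i+1}v_{i+1}+\cdots$ with coefficients in $F[T]$ has norm at most $w_0(g_i)+n_i$. Moreover, $B_\fo$ and $\bigoplus\fo[T]v_i$ agree up to a fixed power of $\pi$. Writing $\bar w$ for the quotient norm, we obtain
\[
w_a(\det B_k)\leq \bar w(\det B_k)+\dim B_k\Big(\sum_\nu\frac{D_\nu}{D}\,m(\nu)\cdot a+O\Big(1+\frac{|a|}{k+1}\Big)\Big).
\]
Now average over $a$ and $k$ with the weights $\exp(-\epsilon(k+\sum ja_{ij}))$, and multiply by $\epsilon$. The error term tends to zero, and the mean of $\epsilon a_{ij}$ tends to $1/j$. Since the basis of $P$ has determinant in $\C^*$, we get
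\[
0\leq\Theta(B)+\sum_\nu\frac{D_\nu}{D}\sum_{i,j}\frac{m_{ij}(\nu)}{j}.
\]
By \eqref{eq:face} and \eqref{eq:minors}, one of the points $h_\nu$ has $\Gamma_J\leq\Psi(\beta^J)$.

\smallskip
\emph{Step 5. Conclusion.}
We have $\sum_{J\geq j}\omega_J=1/(j-1)$. Hence $\sum_J\omega_J=1$ and $\beta^*+\sum_J\omega_J\beta^J=2\beta^0$. By concavity and \eqref{eq:beta0},
\[
\Theta'+\sum_J\omega_J\Gamma_J\leq\Psi(\beta^*)+\sum_J\omega_J\Psi(\beta^J)\leq2\Psi(\beta^0)=0.
\]
This proves Theorem \ref{thm:remainder}. \qed

\section{Second fundamental forms and polars}\label{sec:polars}

\subsection{Proof of Theorem \ref{thm:II}}
Let $\nu\mapsto Q_\nu$ be a linear map from a vector space $N^*$ to the symmetric bilinear forms on a vector space $T$. For a subspace $K\subset T$, put
\[
N^*(K)=\{\nu\mid Q_\nu|_{K\times K}=0\},\qquad q(K)=\codim N^*(K).
\]

\begin{lem}\label{lem:quadrics}
The codimension $\gamma$ of the base locus $\{z\mid Q_\nu(z,z)=0\text{ for all }\nu\}$ satisfies
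\[
\gamma\geq\min_K\big(q(K)+\tfrac12\codim K\big).
\]
\end{lem}

\begin{proof}
We argue by induction on $\dim T$. Let $Z$ be a component of the base locus of codimension $\gamma$. For general $z\in Z$, the linear forms $Q_\nu(z,\cdot)$ vanish on $T_zZ$. So the pairs $(z,\nu)$ with $z\in Z$ general and $Q_\nu(z,\cdot)=0$ form an irreducible variety of codimension at most $2\gamma$ in $T\times N^*$.

Let $\nu$ be a general point of its image in $N^*$, and let $K=\ker Q_\nu$. The derivative of a family of symmetric forms of constant rank vanishes on the kernel. Hence the tangent space of the image at $\nu$ lies in $N^*(K)$. The fiber over $\nu$ lies in the base locus of the system restricted to $K$, whose codimension in $K$ we denote by $\gamma'$. Therefore
\[
2\gamma\geq q(K)+\codim K+\gamma'.
\]
If $K=T$, then $\gamma'=\gamma$ and we are done. Otherwise, induction gives $K'\subset K$ with $\gamma'\geq q(K')+\frac12(\codim K'-\codim K)$. Then $2\gamma$ is at least the sum of the values of $q+\frac12\codim$ at $K$ and at $K'$.
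\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:II}]
Near a general point, write $W$ as the graph of a holomorphic map $G$. Let $N^*$ be the dual of the target of $G$. The conormal vectors at the point over $z$ are $(-d(\nu G)_z,\nu)$ for $\nu\in N^*$, and the second fundamental form $Q_\nu$ is the Hessian of $\nu G$ at $z$.

On a small open set, choose subspaces $K_z$ that depend holomorphically on $z$ and minimize $q+\frac12\codim$, with $q=q(K_z)$ and $k=\codim K_z$ constant. By Lemma \ref{lem:quadrics}, $q+k/2\leq\gamma$. Let
\[
\cN=\{(z,\nu)\mid\nu\in N^*(K_z)\},\qquad p(z,\nu)=(-d(\nu G)_z,\nu).
\]
We claim that $\dim\ker dp\geq\dim W-5k$ at a general point $(z,\nu)$ of $\cN$.

Extend $\nu$ to a local section of $\cN$, and write $K=K_z$. The form $Q_\nu$ has rank at most $2k$, so $K_1=K\cap\ker Q_\nu$ has codimension at most $3k$. Let $C$ be the third derivative of $\nu G$ at $z$, with $\nu$ held constant. It is a symmetric trilinear form. Since the rank of $Q_\nu$ is locally constant on $\cN$,
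\begin{equation}\label{eq:codazzi}
Q_{\partial_\xi\nu}=-C(\xi,\cdot,\cdot)\quad\text{on }K_1\times K_1
\end{equation}
for every tangent vector $\xi$. Let $K_2\subset K_1$ be the kernel of $C|_{K_1}$, and let $b$ be its codimension in $K_1$. By \eqref{eq:codazzi} and the symmetry of $C$, the assignment $\xi\mapsto\partial_\xi\nu$ defines a linear map
\[
K_1\to N^*(K_2)/N^*(K),
\]
whose kernel $K_3$ lies in $K_2$. By the minimality of $K$, the target has dimension
\[
q(K)-q(K_2)\leq\tfrac12(\codim K_2-k)\leq k+b/2.
\]
The map has rank at least $b$, so $b\leq2k$. Thus the target has dimension at most $2k$, and $\codim K_3\leq5k$. For $\xi\in K_3$, the vector $(\xi,0)$ is tangent to $\cN$, and $dp(\xi,0)=(-Q_\nu(\xi,\cdot),0)=0$. This proves the claim.

The fiber of $p$ through $(z,\nu)$ therefore maps isomorphically onto a submanifold $W_0\subset W$ of codimension at most $5k$. Let $U$ be the annihilator of the tangent space of the image of $p$ at $p(z,\nu)$. Since $\dim\cN$ is the dimension of the ambient space minus $q$, we have $\dim U=\dim W_0+q$. Denote by $x$ the point of $W$ over $z$. On $\cN$ we have $\langle p,dx\rangle=0$, and also $\langle p,x\rangle=0$ because $W$ is a cone. So $\langle dp,x\rangle=0$, which gives $W_0\subset U$. Take for $W'$ a component of $W\cap U$ containing $W_0$.
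\end{proof}

\subsection{Independence of polars}
Let $W$ and $\gamma$ be as in Theorem \ref{thm:II}. Let $g_1,\dots,g_M$ be forms of degree $d$ that vanish on $W$. We fix a real number $\tau\geq\max\{80,8d+4\}$ and assume:
\begin{equation}\label{eq:hyp}
\text{for general $x\in W$, every combination $g$ of index $i$ has }\rk(g|_{T_xW})\geq\tau i.
\end{equation}
Put $\Delta=\gamma-M$. For $h\in T_xW$, let $r_j(x,h)$ be the rank at $h$ of the differentials of the $(j-1)M$ functions $g_i^{(j')}(x;\cdot)$ on $T_xW$, where $2\leq j'\leq j$.

\begin{prop}\label{prop:polars}
We have $\Delta\geq0$. Moreover, let $2\leq j\leq J\leq d$, let $Q\geq0$ be an integer, and set
\[
\iota=\frac{16\Delta+2Q}{\tau/2-4d-1}.
\]
Then, for general $x\in W$, the closed cone
\[
Z_x=\{h\in T_xW\mid g_i^{(j')}(x;h)=0\text{ for all $i$ and all $j'\leq J$},\ \ r_j(x,h)<(j-1)(M-\iota)\}
\]
is empty or has codimension greater than $(J-1)M+Q$ in $T_xW$.
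\end{prop}

\begin{proof}
Choose $W'$, $q$ and $k$ by Theorem \ref{thm:II}, so that $W'$ meets a smooth dense open subset of $W$ on which \eqref{eq:hyp} holds and $\dim Z_x$ is constant. Let $U$ be the span of $W'$, and write $\codim_UW'=M+\Delta_1$. Then $\Delta_1+k/2\leq\Delta$. From now on, all forms are restricted to $U$. For general $x\in W'$, the space $T_xW'\subset U$ has codimension at most $5k$ in $T_xW$. So \eqref{eq:restrict} shows that a combination $g$ of index $i$ satisfies
\begin{equation}\label{eq:rankU}
\rk g\geq\tau i-10k.
\end{equation}
Apply Lemma \ref{lem:katz} with $\cK=U$ and $\kappa=0$ to the forms $g_i$ with $i>20k/\tau$. This gives $\Delta_1\geq-20k/\tau\geq-k/4$. Hence $\Delta\geq k/4\geq0$ and
\begin{equation}\label{eq:surplus}
5k+4\Delta_1\leq3k+4\Delta\leq16\Delta.
\end{equation}

Suppose that $Z_x$ is non-empty of codimension at most $(J-1)M+Q$. We construct a large subset of $U^3$, and then show that it cannot exist.

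\smallskip
\emph{Step 1. Construction.}
Put $w=\dim W'$. The pairs $(x,h)$ with $x\in W'$ general and $h\in Z_x\cap T_xW'$ form a set of dimension at least $2w-(J-1)M-Q$. At each pair, the relations among the differentials that define $r_j$ form a space of dimension greater than $(j-1)\iota$. So there is a polynomial
\[
G(x;h)=\sum_{j'=2}^{J}G_{j'}^{(j')}(x;h)\qquad\text{with}\quad d_hG|_{T_xW'}=0\text{ at this pair},
\]
where each $G_{j'}$ is a combination of the $g_i$, and the largest of their indices is some $i'>\iota$. For given $i'$, these polynomials depend on at most $(J-1)i'$ parameters. Hence one fixed $G$ works on a smooth irreducible set $\cY$ of pairs with
\[
\dim\cY\geq2w-(J-1)M-Q-(J-1)i'.
\]

For $(x,h)\in\cY$, let $\Xi\subset T_xW'$ be the space of those $\xi$ for which $(0,\xi)$ is tangent to $\cY$. Then $\dim\Xi\geq\dim\cY-w$. Differentiating the relation shows that $\xi\mapsto d_h^2G(\xi,\cdot)$ maps $\Xi$ to the conormal space of $W'\subset U$ at $x$, which has dimension $M+\Delta_1$. Let $b$ be the rank of this map. The combinations $g$ for which $dg_x$ lies in its image form a space of dimension at least $b-\Delta_1$. So one of them, possibly zero, has index $i''\geq b-\Delta_1$.

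After shrinking $\cY$, the numbers $b$ and $i''$ are constant. Fixing $g$ costs at most $i''$ dimensions. We obtain a set of triples $(x,h,\xi)$, with $(x,h)\in\cY$ and $\xi\in\Xi$, of dimension at least $2\dim\cY-w-b-i''$. It is contained in
\[
\cK=\{(x,h,\xi)\in U^3\mid d_h^2G(x;h)(\xi,\cdot)=dg_x\}.
\]
Put $i^*=\max\{i',i''\}>\iota$. The codimension of our set in $U^3$ is at most
\begin{equation}\label{eq:upper}
(2J+1)M+4\Delta_1+2Q+2Ji^*.
\end{equation}
For every $i$, the following $2J+1$ forms of degree $d$ on $U^3$ vanish on it:
\begin{equation}\label{eq:forms}
g_i(x),\qquad g_i^{(j')}(x;h),\qquad d_hg_i^{(j')}(x;h)(\xi)\qquad(1\leq j'\leq J).
\end{equation}

\smallskip
\emph{Step 2. Contradiction.}
Consider the subspace $\{(\alpha_1v,\alpha_2v,\alpha_3v)\mid v\in U\}$ of $U^3$, for general $\alpha\in\C^3$. The cone $\cK$ is defined by forms of degree $d-1$. It meets this subspace in the critical locus of a combination of index $i^*$, because the $G_{j'}$ and $g$ are multiplied by distinct monomials in $\alpha$ with non-zero coefficients. By \eqref{eq:rankU},
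\[
\codim\cK\geq\max\{0,2\kappa\}\geq\kappa,\qquad\text{where }\kappa=\tfrac12\tau i^*-5k.
\]
In the same way, the forms \eqref{eq:forms} restrict to non-zero multiples of $g_i(v)$ by distinct monomials in $\alpha$. So a combination of them that involves $g_i$, and no later form, has rank at least $\tau i-10k$.

List the forms \eqref{eq:forms} with $i>i^*$ by increasing $i$. Since $\tau\geq2(2J+1)$, they satisfy the hypothesis of Lemma \ref{lem:katz}. So \eqref{eq:upper} is at least $\kappa+(2J+1)(M-i^*)$. Together with \eqref{eq:surplus}, this gives
\[
(\tau/2-4J-1)\,i^*\leq5k+4\Delta_1+2Q\leq16\Delta+2Q,
\]
which contradicts $i^*>\iota$.
\end{proof}

\section{K-stability of complete intersections}\label{sec:proof}

Let $X$ be as in Theorem \ref{thm:main}. Put $V=\C^{n+c+1}$, and let $\widehat X=\{f_1=\dots=f_c=0\}\subset V$ be the affine cone over $X$. Write $O=\C[[\pi]]$ and $V_L=V\otimes O/\pi^L$. We regard $V_L$ as a complex vector space. For $1\leq t\leq L$, the coefficient of $\pi^{t-1}$ in $f_i$ is a form of degree $d$ on $V_L$. We call it an \emph{equation of level $t$}.

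\subsection{Ranks of the equations}
The next lemma is where the smoothness of $X$ is used globally.

\begin{lem}\label{lem:rank}
Let $x$ be an $O$-point of $\widehat X\setminus0$. Let $\Lambda_x$ be a submodule of colength $A\leq L$ of the tangent module $T_x\widehat X\cong O^{n+1}$, and let $T\subset V_L$ be its image. If $g$ is a linear combination of equations, and $t$ is the highest level that occurs in it, then
\[
\rk(g|_T)\geq\frac{\rho t-dA}{d-1}.
\]
\end{lem}

\begin{proof}
The form $g$ is the coefficient of $\pi^{t-1}$ in $f=\sum y_if_i$, where $y\in O^c$ is non-zero modulo $\pi$. Let $\bar f$ be the reduction of $f$, and let $\bar T$ be the tangent space of $\widehat X$ at $x(0)$.

We first check that $\rk(\bar f|_{\bar T})\geq\rho$. On the critical locus of $\bar f|_{\bar T}$ we have $\bar f=0$. Impose the remaining $c-1$ equations of $\widehat X$, and the $c$ equations that say that $d\bar f$ vanishes on a complement of $\bar T$. As $X$ is smooth, only the origin remains. So the critical locus has dimension at most $2c-1=n+1-\rho$.

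Choose coordinates on $T_x\widehat X$ in which $\Lambda_x=\bigoplus_a\pi^{\lambda_a}O$, with $\lambda_1\geq\lambda_2\geq\cdots$ and $\sum\lambda_a=A$. The critical locus of $g|_T$ lies in the cone
\[
Z=\{h\in(O/\pi^L)^{n+1}\mid\pi^{\lambda_a}\partial_af(h)\equiv0\bmod\pi^t\text{ for all }a\}.
\]
For $i\geq0$, let $b_i$ be the number of $a$ with $\lambda_a\geq t-(d-1)i$. The derivatives $\partial_a\bar f$ for the other values of $a$ define a cone of codimension at least $\rho-b_i$. Choose a subspace $E_i\subset\C^{n+1}$ of dimension $\max\{\rho-b_i,0\}$ that meets this cone only at the origin. By looking at leading terms in $\pi$, we see that $\bigoplus_i\pi^iE_i$ meets $Z$ only at the origin. Hence
\[
\codim Z\geq\sum_i\dim E_i=\sum_{a=1}^{\rho}\#\{i\geq0\mid(d-1)i<t-\lambda_a\}\geq\frac{\rho t-A}{d-1}.
\]
Since $T$ has codimension $A$ in $(O/\pi^L)^{n+1}$, the lemma follows.
\end{proof}

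\subsection{The polydisc of a divisor}
Let $E$ be a prime divisor over $X$. Choose a smooth affine open subset $Y$ of a birational model of $X$, meeting $E$, such that $E=\{y=0\}$ is smooth, $K_{Y/X}=(A_X(E)-1)E$, and $Y\to X$ lifts to a map $\tilde x\colon Y\to\widehat X\setminus0$. Fix a positive multiple $b$ of $\rho$, put $A=bA_X(E)$, and set
\[
\cU=\{(p,\lambda,\mu,\pi)\in Y\times\mathbb G_m^2\times\mathbb A^1\mid y(p)=\pi^b\mu\},\qquad\chi(p,\lambda,\mu,\pi)=\lambda\,\tilde x(p).
\]
Then $\cU$ is smooth over $\mathbb A^1$ with irreducible special fiber. The relative Jacobian determinant of $\chi\colon\cU\to\widehat X\setminus0$ is $\pi^A$ times a unit.

Let $\fo$ be the local ring of $\cU$ along the special fiber. Expand $\chi$ in relative \'etale coordinates $u$ at the tautological $\fo$-point of $\cU$. For an integer $L\geq A$ and general vectors $v_1,\dots,v_c\in V$, define the polydisc
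\[
\varphi(u,u')=\chi(u)+\pi^L(u'_1v_1+\dots+u'_cv_c).
\]
It has the following properties. First, $a(\varphi)=A+cL$. Second, $w_\varphi(f_i)\geq L$. Third, $w_\varphi(g)\geq\min\{b\ord_E(g|_X),L\}$ for every form $g$ on $V$. Adjoining a root of $\pi$ amounts to multiplying $b$ and $L$ by the same integer.

\begin{lem}\label{lem:lower}
Fix $k_0$. If $L/b$ is large enough, then $\Theta(\varphi)\geq(n+1)\,b\,S_{k_0}+cL/d$.
\end{lem}

\begin{proof}
Take $L/b$ larger than $\ord_E$ of every non-zero section of degree at most $k_0$. Then an element of $R$ of weight $\lambda$, for the subfiltration generated in these degrees, lifts to a form $g$ on $V$ with $w_\varphi(g)\geq b\lambda$. Lift in this way a homogeneous basis of $R$ compatible with the subfiltration. Since $f_1,\dots,f_c$ is a regular sequence, the products $f^mg$ form a basis of $\C[V]$, and $w_\varphi(f^mg)\geq L|m|+b\lambda$. With the weights that define $\Theta$, the mean of $\epsilon|m|$ tends to $c/d$, and the mean of $\epsilon\lambda$ tends to $(n+1)S_{k_0}$. Now apply \eqref{eq:det}.
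\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:delta}}
Fix $k_0$, and take $L/b$ as in Lemma \ref{lem:lower}. After multiplying $b$ and $L$ by an integer, Theorem \ref{thm:remainder} provides contact points $h_2,\dots,h_d$ of $\varphi$. We bound the numbers $\Gamma_J$ from below.

\smallskip
\emph{Step 1. The variety of jets.}
The sections of $\cU\to\mathbb A^1$ over $O/\pi^L$ form a smooth irreducible variety. Let $W\subset V_L$ be the closure of its image under $\chi$. It is a cone on which the equations of all levels vanish. By generic smoothness, the tangent space of $W$ at a general point $x$ is the image of a submodule $\Lambda_x$ of colength $A$, as in Lemma \ref{lem:rank}.

Let $g_1,\dots,g_M$ be the equations of level greater than $dA/\rho$, listed by increasing level. Thus
\[
M=c\,(L-dA/\rho).
\]
A combination of index $i\geq1$ has highest level at least $dA/\rho+i/c$. By Lemma \ref{lem:rank}, condition \eqref{eq:hyp} holds with $\tau=\rho/(c(d-1))$. The hypothesis \eqref{eq:range} gives $\tau\geq40\,d\log d$. As $d\geq3$, it follows that $\tau\geq\max\{80,8d+4\}$ and
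\begin{equation}\label{eq:numerics}
\tau/2-4d-1\geq\max\{48,\ 2d\log d\}.
\end{equation}
So Proposition \ref{prop:polars} applies, and $\gamma=M+\Delta$ with $\Delta\geq0$.

\smallskip
\emph{Step 2. Specializing the contact points.}
Fix $J$ and write $\ell_j=\ell_j(h_J)$. Spread out $h_J$ to a morphism $h\colon\cU'\to V$, where $\cU'\to\cU$ is smooth and dominates the special fiber. After shrinking, the $\psi^{(j)}(h)$ are regular for $j\leq J$, and the lattices $\Lambda_j(h)$ commute with specialization to every $O$-point of $\cU'$.

Fix an $O$-point of $\cU$ that is general modulo $\pi^L$, with image $x\in W$. Let $\cS\subset T_xW$ be the set of values of $h$ modulo $\pi^L$ at the $O$-points of $\cU'$ above it. By the definition of a contact point, the image of the differential of this parametrization is $\Lambda_J(h)$ modulo $\pi^L$. Hence
\begin{equation}\label{eq:codimS}
\codim_{T_xW}\cS\leq\ell_J.
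\end{equation}
Next, $f_i\circ\varphi$ is divisible by $\pi^L$, and
\[
f_i(x+sh)=(f_i\circ\varphi)\Big(\sum_js^j\psi^{(j)}(h)\Big).
\]
So all polars of order at most $J$ of the $g_i$ vanish on $\cS$. Differentiating this identity in $h$ shows that the differentials of the polars of order at most $j$ vanish on the image of $\Lambda_j(h)$. Hence
\begin{equation}\label{eq:rj}
r_j(x,h)\leq\ell_j\qquad\text{for }h\in\cS\text{ and }j\leq J.
\end{equation}

\smallskip
\emph{Step 3. The case $J=2$.}
For $h\in\cS$, the formal curve $\varphi(s\psi^{(1)}(h)+s^2\psi^{(2)}(h))$ modulo $\pi^L$ lies in $W$. It agrees with $x+sh$ modulo $s^3$. So $\cS$ lies in the base locus of the second fundamental form of $W$ at $x$. By \eqref{eq:codimS},
\begin{equation}\label{eq:G2}
\Gamma_2=\tfrac12\ell_2\geq\tfrac12(M+\Delta).
\end{equation}

\smallskip
\emph{Step 4. The case $J\geq3$.}
Put $Q=\max\{\ell_J-(J-1)M,0\}$, and let $\iota$ be as in Proposition \ref{prop:polars}. If $\ell_j<(j-1)(M-\iota)$ for some $j$, then $\cS\subset Z_x$ by \eqref{eq:rj}, and \eqref{eq:codimS} contradicts that proposition. Hence $\ell_j\geq(j-1)(M-\iota)$ for all $j\leq J$. By the definition of $Q$, we also have $\ell_J\geq(J-1)(M-\iota)+Q$. Put $\eta_J=\sum_{j=2}^J1/j\leq\log d$. Using \eqref{eq:numerics}, we obtain
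\begin{equation}\label{eq:GJ}
\Gamma_J=\frac{\ell_J}{J}+\sum_{j=2}^{J-1}\frac{\ell_j}{j(j+1)}\geq\eta_J(M-\iota)+\frac QJ\geq\eta_J\Big(M-\frac\Delta3\Big).
\end{equation}

\smallskip
\emph{Step 5. Conclusion.}
We have $\sum_J\omega_J\eta_J=\sum_{j=2}^d\frac1{j(j-1)}=1-\frac1d$ and $\omega_2\eta_2=\frac14$. So the gain in \eqref{eq:G2} covers the loss in \eqref{eq:GJ}:
\[
\sum_J\omega_J\Gamma_J\geq\Big(1-\frac1d\Big)M+\frac\Delta4-\frac34\cdot\frac\Delta3=\Big(1-\frac1d\Big)M.
\]
Theorem \ref{thm:remainder} and Lemma \ref{lem:lower} now give
\[
(n+1)\,b\,S_{k_0}+\frac{cL}d\leq A+cL-\Big(1-\frac1d\Big)c\Big(L-\frac{dA}\rho\Big)=\Big(1+\frac e\rho\Big)A+\frac{cL}d.
\]
Cancel $cL/d$, divide by $b$, and let $k_0\to\infty$. By \eqref{eq:fujita}, this proves \eqref{eq:main} and the stated bound for $\delta(X)$.

Finally, $n+1=r+e$, so $(n+1)\rho-r(\rho+e)=e(\rho-r)$. This is positive, because $\rho-r=c(d-3)+1$. Hence $\delta(X)>1$, and $X$ is K-stable and K\"ahler--Einstein. \qed

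\end{document}
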